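\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\def\Pr{\mathop{\rm Pr}\nolimits}

\begin{document}
\title{The Critical Number of Colours on $\Z^d$ is Exactly $2d$\\ in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On the $\Delta$-regular tree, the antiferromagnetic $q$-state Potts model with edge weight $\beta$ has its phase transition at $q=(1-\beta)\Delta$. This threshold is believed to control the model on other graphs, but for $q\geq3$ the known comparisons with the tree break down in the presence of short cycles.

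We prove an identity for the Euler characteristic of two-coloured clusters which gives an exact comparison on every bipartite graph. It shows that, for all $q$ and $\beta$, no bipartite graph of maximum degree $\Delta$ has a larger susceptibility than the tree. It also shows that, for every $d\geq2$, no equilibrium measure on $\Z^d$ breaks the colour symmetry when $q\geq 2d(1-\beta)$. For proper colourings ($\beta=0$) and all large $d$, we prove that this bound cannot be improved by even one colour: a periodic measure of maximal entropy which breaks the colour symmetry exists if and only if $q<2d$.
\end{abstract}

\section{Introduction}

Let $q\geq 2$ be an integer and let $\beta\in[0,1]$. On a finite graph $G=(V,E)$, the antiferromagnetic Potts model gives a \emph{configuration} $\sigma\colon V\to[q]=\{1,\dots,q\}$ the probability
\[\Pr_G[\sigma]=\frac1{Z_G}\,\beta^{|\{uv\in E\,:\,\sigma_u=\sigma_v\}|},\]
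where $Z_G$ normalises and $0^0=1$. We call the elements of $[q]$ \emph{colours}. For $\beta=0$ we get a uniformly random proper colouring, and we refer to this case as the \emph{$q$-colourings model}.

On the $\Delta$-regular tree the phase transition is now located. Jonasson~\cite{Jon} treated colourings and Galanis, Goldberg and Yang~\cite{GGY} treated $q=3$. After further cases in~\cite{dBBR,BBBR}, Wu, Xu and Yang~\cite{WXY} proved that the Gibbs measure is unique precisely when
\begin{equation}\label{eq:tree}
q\geq(1-\beta)\Delta,
\end{equation}
except at $(q,\beta)=(\Delta,0)$, where frozen colourings exist.

A main reason for studying the tree is the expectation that it is the graph on which order appears first. For the Ising and hard-core models there are theorems to this effect~\cite{Fisher,Weitz}. For general multi-state systems the expectation is false~\cite{Sly}. For the Potts model, the results of~\cite{CLMM,CL} come close to~\eqref{eq:tree}, but they require the graph to have no short cycles.

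The basic example with short cycles is the lattice $\Z^d$, where $\Delta=2d$. Colourings of $\Z^d$ have a unique Gibbs measure when $q>4d$~\cite{SS}, and indeed when $q>3.53d$~\cite{GMP}; see also~\cite{Yang} for rapid mixing above $(1+1/e)\Delta$ colours. In the other direction, long-range order in high dimensions was proved for $q=3$ in~\cite{Peled,GKRS,FSp}, and by Peled and Spinka~\cite{PS} whenever $d\geq Cq^{10}\log^2q$ (see~\cite{PS2} for positive temperature). Koteck\'y, Sokal and Swart~\cite[Section~1.4]{KSS} suggested that the critical number of colours is about $2d$. Peled and Spinka~\cite{PS} asked whether there is a single critical number $q_c(d)$, and whether $q_c(d)/d$ has a positive limit. The goal of this paper is to find the exact number of colours at which the symmetry breaks.

\subsection{Our results}

Let $\Lambda_n=\{1,\dots,n\}^d$, viewed as an induced subgraph of $\Z^d$. A probability measure $\nu$ on $[q]^{\Z^d}$ is \emph{periodic} if it is invariant under a finite-index group of translations. We write $\nu_{\Lambda_n}$ for its marginal on $\Lambda_n$ and $D(\cdot\,\|\,\cdot)$ for relative entropy.

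\begin{definition}\label{def:order}
A periodic measure $\nu$ is an \emph{equilibrium measure} if $D(\nu_{\Lambda_n}\|\Pr_{\Lambda_n})=o(n^d)$. The model is \emph{ordered} on $\Z^d$ if some equilibrium measure is not invariant under all permutations of the colours.
\end{definition}

For $\beta>0$ the equilibrium measures are the periodic Gibbs measures~\cite[Chapter~15]{Geo}. For $\beta=0$ they are the periodic Gibbs measures of maximal entropy, as studied in~\cite{GKRS,PS}. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a $d_0$ such that, for all $d\geq d_0$ and $q\geq2$, the $q$-colourings model on $\Z^d$ is ordered if and only if $q<2d$. When $q<2d$, there is an equilibrium measure, invariant under parity-preserving translations, under which the colour of the origin is not uniform.
\end{theorem}

One direction holds at every temperature and already in two dimensions. It includes the case of equality in~\eqref{eq:tree}.

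\begin{theorem}\label{thm:disorder}
Let $d\geq2$, $q\geq2$ and $\beta\in[0,1]$. If $q\geq2d(1-\beta)$, then the Potts model on $\Z^d$ is not ordered.
\end{theorem}

Behind Theorem~\ref{thm:disorder} is a comparison with the tree which holds on all bipartite graphs. The \emph{correlation} of two vertices is
\[\rho_G(u,w)=\frac{q\Pr_G[\sigma_u=\sigma_w]-1}{q-1},\]
and $\sum_u|\rho_G(u,w)|$ is the \emph{susceptibility} at $w$.

\begin{theorem}\label{thm:bip}
Let $q\geq2$ and $\beta\in[0,1]$. For every finite bipartite graph $G=(V,E)$ and every $w\in V$,
\[\sum_{u\in V}\big(q-(1-\beta)\deg u\big)\,|\rho_G(u,w)|\leq q,\]
with equality when $G$ is a tree. In particular, if $G$ has maximum degree at most $\Delta$ and $q>(1-\beta)\Delta$, then the susceptibility is at most $q/(q-(1-\beta)\Delta)$.
\end{theorem}

On a tree, vertices at distance $r$ have $|\rho_G|=\big(\frac{1-\beta}{q-1+\beta}\big)^r$. Summing over $r$ shows that $q/(q-(1-\beta)\Delta)$ is the susceptibility of the infinite $\Delta$-regular tree. Both the bound and its range of validity are therefore optimal. For $q=2$ the susceptibility bound follows from the work of Fisher~\cite{Fisher}.

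Our theorems concern the breaking of the colour symmetry. For $q\geq2d$ we do not prove that the equilibrium measure is unique, since we do not exclude several colour-symmetric ones. The question in~\cite{PS} is phrased in terms of uniqueness, and Theorem~\ref{thm:main} answers its symmetry-breaking version. We have not computed $d_0$.

\subsection{Application}

A \emph{Kempe chain} of a proper colouring is a connected component of the subgraph induced by two colours. The sampling algorithm of Wang, Swendsen and Koteck\'y~\cite{WSK} moves by exchanging the two colours on such chains. Our proofs give the following information about their size.

\begin{corollary}\label{cor:kempe}
Let $G$ be a finite bipartite graph of maximum degree $\Delta<q$, and let $a\neq b$ be colours. In a uniformly random proper $q$-colouring in which $w$ has colour $a$, the $ab$-chain of $w$ has expected size at most $q/(q-\Delta)$.

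For $d\geq d_0$, infinite Kempe chains occur in some equilibrium measure of the $q$-colourings model on $\Z^d$ if and only if $q<2d$.
\end{corollary}

\section{Proof Approach}\label{sec:approach}

In this section we state the lemmas from which the theorems follow. We first translate order into the existence of infinite two-coloured clusters. To exclude such clusters we count their vertices and their edges, with signs. To produce them we use reflections of $\Z^d$, which limit how strongly two neighbours can be correlated when all clusters are finite. This settles every $q$ except $2d-1$, and for that value we need a strict form of the reflection inequality.

Throughout, $t=1-\beta$. On a bipartite graph we put $\iota_v=1$ for even vertices and $\iota_v=-1$ for odd vertices. We write $\nu(F)$ for the expectation of $F$, $H$ for Shannon entropy, and $h(\nu)$ for entropy per site. We use three standard facts, all valid for $\beta=0$ as well.
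\begin{itemize}
\item[(F1)] Equilibrium measures are Gibbs measures (the Lanford--Ruelle theorem; see~\cite[Chapter~4]{Ruelle}).
\item[(F2)] The translation-invariant equilibrium measures form a non-empty compact convex set. They are the translation-invariant maximisers of $h(\nu)+\log\beta\cdot\sum_{i=1}^d\nu(\sigma_0=\sigma_{e_i})$, where $0\log0=0$~\cite[Chapter~3]{Ruelle}.
\item[(F3)] Let $\lambda_n$ be distributions on $[q]^{D_n}$, where $D_n\subset\Z^d$ is finite and $|\partial D_n|=o(|D_n|)$. If $\lambda_n$, seen from a uniformly random site of $D_n$, converges to $\nu$, then $\nu$ is translation invariant and $h(\nu)\geq\limsup H(\lambda_n)/|D_n|$~\cite{Mis}.
\end{itemize}

\subsection{Kempe clusters}

We use the cluster representation of~\cite{WSK,FS}. Given $\sigma$, declare each bichromatic edge \emph{open} independently with probability $t$, and let $\omega$ be the set of open edges. On a finite graph the pair $(\sigma,\omega)$ has weight
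\begin{equation}\label{eq:joint}
t^{|\omega|}\beta^{|E\setminus\omega|}\,\one[\text{every edge of $\omega$ is bichromatic}].
\end{equation}
We keep the notation $\Pr_G$ and $\nu$ for the joint laws.

For colours $a\neq b$, an \emph{$ab$-cluster} is a component of the graph formed by the vertices coloured $a$ or $b$ and the open edges between them. Let $\cK_{ab}$ be the set of $ab$-clusters. When $\beta=0$ these are the Kempe chains. On a bipartite graph the quantity
\[o(K)=\iota_v\big(\one[\sigma_v=a]-\one[\sigma_v=b]\big)\in\{-1,1\}\]
is the same for all $v$ in a cluster $K\in\cK_{ab}$. We call it the \emph{orientation} of $K$.

To \emph{flip} $K$ is to exchange $a$ and $b$ on it, keeping $\omega$. This preserves the weight~\eqref{eq:joint}. So, under $\Pr_G$, the orientations are independent fair signs given $\omega$ and the positions of the other $q-2$ colours. By (F1), flipping finitely many finite clusters also preserves every equilibrium measure.

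\begin{lemma}\label{lem:criterion}
Let $\nu$ be an equilibrium measure.
\begin{enumerate}
\item If almost surely all clusters are finite, then $\nu$ is invariant under permutations of the colours.
\item If $\nu$ is translation invariant and the origin lies in an infinite $12$-cluster with positive probability, then there is an equilibrium measure $\nu'$, invariant under parity-preserving translations, with $\nu'(\sigma_0=1)>\nu'(\sigma_0=2)$.
\end{enumerate}
\end{lemma}

\subsection{The cluster identity}

If a finite cluster $K$ has $|K|$ vertices and $e(K)$ open edges, let $c(K)=e(K)-|K|+1\geq0$ be the dimension of its cycle space. The next identity is where the tree threshold enters.

\begin{lemma}\label{lem:identity}
For every finite bipartite graph, every colour $a$ and every $\sigma$ of positive probability,
\[\E\Big[\sum_{b\neq a}\ \sum_{K\in\cK_{ab}}o(K)\big(1-c(K)\big)\ \Big|\ \sigma\Big]=\sum_{v}\iota_v\,(q-t\deg v)\Big(\one[\sigma_v=a]-\frac1q\Big).\]
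\end{lemma}

The coefficients $q-t\deg v$ are non-negative under~\eqref{eq:tree}, and cycles appear with a minus sign. Theorem~\ref{thm:bip} follows by correlating the identity with one spin. Applying the identity in an external field gives the following bound.

\begin{lemma}\label{lem:moment}
Let $d\geq2$ and $q\geq2dt$. There is an $A=A(d,q,\beta)$ such that, for all $n$, all colours $a\neq b$ and all $\eta\in[0,1/2]$,
\[\log\E_{\Lambda_n}\prod_{K\in\cK_{ab}}\cosh(\eta|K|)\leq A(\eta^2n^d+n^{d-1}).\]
\end{lemma}

Lemmas~\ref{lem:criterion}--\ref{lem:moment} and Theorem~\ref{thm:bip} are proved in Section~\ref{sec:clusters}.

\subsection{Mirror positivity}

Call a measure on $[q]^{\Z^d}$ \emph{symmetric} if it is invariant under all automorphisms of $\Z^d$ and all permutations of the colours. For a symmetric $\nu$ put
\[\phi_x=\sqrt{q/2}\;\iota_x\big(\one[\sigma_x=1]-\one[\sigma_x=2]\big),\qquad C(x-y)=\nu(\phi_x\phi_y).\]
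Then $C(0)=1$. We consider two reflections $\theta$. The \emph{axis} reflection changes the sign of $x_1$ and has normal $\alpha=e_1$. The \emph{diagonal} reflection exchanges $x_1$ and $x_2$ and has normal $\alpha=e_1-e_2$. Each preserves parity and fixes the \emph{mirror} $\{x\in\Z^d:\alpha\cdot x=0\}$. For a function $F$ of the configuration, let $(\theta F)(\sigma)=F(\sigma\circ\theta)$.

\begin{definition}\label{def:mirror}
A symmetric measure $\nu$ is \emph{mirror-positive} if, for both reflections,
\[\nu\big((F+g)\,\theta(F+g)\big)\geq0\]
whenever $F=\sum_{\alpha\cdot x\geq0}f(x)\phi_x$ with $f$ real and absolutely summable, and $g$ is a bounded real function of the colours on the mirror.
\end{definition}

Replacing $g$ by its multiples, we get
\begin{equation}\label{eq:CS}
\nu(F\,\theta F)\,\nu(g^2)\geq\nu(Fg)^2.
\end{equation}

This is a restricted form of reflection positivity through sites~\cite{FILS}. The usual source of reflection-positive measures is the torus, but a diagonal mirror does not separate the torus into two halves. In Section~\ref{sec:mirror} we instead obtain the measure that we need by maximising a suitable functional.

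\begin{lemma}\label{lem:exists}
For all $d\geq2$, $q\geq2$ and $\beta\in[0,1]$ there is a mirror-positive equilibrium measure.
\end{lemma}

\subsection{A convexity inequality}\label{sec:convex}

Write $C(x)=\int e^{ik\cdot x}\dd S(k)$, where $S$ is a probability measure on $(\mathbb R/2\pi\Z)^d$. Let $\varepsilon(k)=\sum_{i=1}^d(1-\cos k_i)$ and $I_0(s)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{s\cos k}\dd k$. For $s\geq0$ define
\[u(s)=\int e^{-s\varepsilon}\dd S,\qquad P(s)=\big(e^{-s}I_0(s)\big)^d,\qquad m(s)=\frac{I_0'(s)}{I_0(s)}.\]
Here $P(s)$ is the return probability of a continuous-time simple random walk, and $u(s)$ is the mean of $C$ at the position of the walk. The function $m$ is a smooth bijection from $[0,\infty)$ to $[0,1)$ with positive derivative. It satisfies $m(s)=s/2+O(s^3)$ and $-P'=d(1-m)P$. We use $m$ as a parameter and put
\[\Phi(m)=\frac{u''(s)}{P(s)},\qquad R(s)=\frac{u''(s)}{-P'(s)}=\frac{\Phi(m)}{d(1-m)}.\]
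Let $\mu$ be the probability measure $-P'(s)\dd s$ on $[0,\infty)$. Its mean is $G_d/d$, where $G_d=d\int_0^\infty P$ is the expected number of visits of simple random walk to its starting point.

\begin{proposition}\label{prop:convex}
Let $d\geq3$, and let $\nu$ be mirror-positive with $C(x)\to0$ as $|x|\to\infty$. Then $\Phi''\geq0$ on $[0,1)$, and
\begin{equation}\label{eq:Rprime}
-\frac{\mathrm dR}{\mathrm dm}=\frac1{d(1-m)^2}\int_m^1(1-y)\,\Phi''(y)\dd y.
\end{equation}
In particular $R$ is non-increasing. Moreover, $\int R\dd\mu=d(1-C(e_1))$ and $\int sR\dd\mu=1$.
\end{proposition}

Proposition~\ref{prop:convex} plays the role of the infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FSS}, whose proof uses reflections through edges. The use of axis and diagonal mirrors to constrain a two-point function is familiar for ferromagnets; see~\cite{MMS} and~\cite[Section~5]{ADC}.

For $q=2d-1$ we also need the convexity to be strict.

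\begin{lemma}\label{lem:strict}
For every $T>0$, the following holds for all sufficiently large $d$. Let $\beta=0$ and $q=2d-1$, and let $\nu$ be a mirror-positive equilibrium measure whose clusters are almost surely finite. Then $\Phi''(m(s))\geq d/16$ for all $s\in[0,T/d]$.
\end{lemma}

These two statements are proved in Section~\ref{sec:twopoint}. There we also recall the short proof of the classical expansion
\begin{equation}\label{eq:G}
G_d=1+\frac1{2d}+\frac3{(2d)^2}+O(d^{-3}).
\end{equation}

\section{Concluding the threshold}\label{sec:conclusion}

In this section we deduce Theorems~\ref{thm:main} and~\ref{thm:disorder} from the statements of Section~\ref{sec:approach}.

\begin{proof}[Proof of Theorem~\ref{thm:disorder}]
Let $\nu$ be an equilibrium measure and fix $a\neq b$. Let $\delta$ be the probability that a vertex lies in an infinite $ab$-cluster, averaged over a period. Put $X=\sum_K\log\cosh(\eta|K|)$, where the sum is over the $ab$-clusters of the restriction of $(\sigma,\omega)$ to $\Lambda_n$.

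A vertex of $\Lambda_n$ which lies in an infinite cluster belongs to one of the $O(n^{d-1})$ clusters of $\Lambda_n$ that meet the boundary. Since $\log\cosh y\geq\max\{0,y-\log2\}$, we have $\nu(X)\geq\eta\delta n^d-o(n^d)$.

The law of $\omega$ given $\sigma$ is the same under $\nu$ and $\Pr_{\Lambda_n}$, so adding $\omega$ does not change the relative entropy. By the entropy inequality and Lemma~\ref{lem:moment},
\[\nu(X)\leq D(\nu_{\Lambda_n}\|\Pr_{\Lambda_n})+\log\E_{\Lambda_n}e^X\leq A\eta^2n^d+o(n^d).\]
Thus $\delta\leq A\eta$ for all small $\eta>0$. So all clusters are almost surely finite, and Lemma~\ref{lem:criterion} completes the proof.
\end{proof}

For the other direction, suppose that $\nu$ is a symmetric equilibrium measure whose clusters are almost surely finite. Write $x\leftrightarrow y$ if $x$ and $y$ lie in the same $12$-cluster. If they do not, then flipping the cluster of $x$ reverses the sign of $\phi_x\phi_y$. Hence, for every event $\mathcal A$ determined by the set $\sigma^{-1}\{1,2\}$,
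\begin{equation}\label{eq:connect}
\nu(\phi_x\phi_y\one_{\mathcal A})=\frac q2\,\nu(x\leftrightarrow y,\ \mathcal A).
\end{equation}
In particular $C\geq0$, and $C(x)\to0$ as $|x|\to\infty$.

\begin{proposition}\label{prop:order}
Let $d$ be sufficiently large. Suppose that $q\leq(1-\beta)(2d-2)$, or that $\beta=0$ and $q=2d-1$. Then every mirror-positive equilibrium measure has an infinite cluster with positive probability.
\end{proposition}

\begin{proof}
Suppose that all clusters are almost surely finite. Then Proposition~\ref{prop:convex} applies and gives
\begin{equation}\label{eq:deficit}
\begin{aligned}
G_d\big(1-C(e_1)\big)-1&=\int s\dd\mu\int R\dd\mu-\int sR\dd\mu\\
&=\iint_{s<s'}(s'-s)\big(R(s)-R(s')\big)\dd\mu(s)\dd\mu(s')\ \geq\ 0.
\end{aligned}
\end{equation}
By colour symmetry, $\nu(\sigma_{e_1}=2\mid\sigma_0=1)=(1+C(e_1))/q$. By~\eqref{eq:connect}, $C(e_1)=\nu(0\leftrightarrow e_1\mid\sigma_0=1)$, and this is at least $t(1+C(e_1))/q$. Therefore $C(e_1)\geq t/(q-t)$.

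If $q\leq t(2d-2)$, then $C(e_1)\geq1/(2d-3)$. By~\eqref{eq:G}, the left-hand side of~\eqref{eq:deficit} is at most $-(2d)^{-2}+O(d^{-3})$. This is negative for large $d$, a contradiction.

Now let $\beta=0$ and $q=2d-1$, so that $C(e_1)=1/(2d-2)$. By~\eqref{eq:G}, the left-hand side of~\eqref{eq:deficit} is at most $A_0d^{-3}$ for an absolute constant $A_0$. Fix $T>6$. For large $d$ we have $m(2/d)\leq2/d$ and $T/(3d)\leq m(T/d)\leq1/2$. So Lemma~\ref{lem:strict} and~\eqref{eq:Rprime} give, for $s\leq2/d$,
\[-\frac{\mathrm dR}{\mathrm dm}\geq\frac1d\int_{2/d}^{T/(3d)}\frac12\cdot\frac d{16}\dd y=\frac{T-6}{96d}.\]
Also $m(2/d)-m(1/d)\geq1/(3d)$ for large $d$, so $R(1/d)-R(2/d)\geq(T-6)/(288d^2)$.

Restrict the double integral in~\eqref{eq:deficit} to $s\leq1/d$ and $s'\geq2/d$. The measure of this region is $(1-P(1/d))P(2/d)$, which tends to $(1-e^{-1})e^{-2}>1/12$. So, for large $d$, the integral is at least $(T-6)/(3456d^3)$. Choosing $T>6+3456A_0$ gives a contradiction.
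\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $q\geq2d$, apply Theorem~\ref{thm:disorder}. For $q\leq2d-1$, take the measure given by Lemma~\ref{lem:exists}. By Proposition~\ref{prop:order} and symmetry, the origin lies in an infinite $12$-cluster with positive probability. Now apply the second part of Lemma~\ref{lem:criterion}.
\end{proof}

These proofs also establish the second statement of Corollary~\ref{cor:kempe}. For $\beta>0$ and large $d$ they give order whenever $q\leq(1-\beta)(2d-2)$, so Theorem~\ref{thm:disorder} is nearly tight at positive temperature too.

\section{Bounds from the cluster identity}\label{sec:clusters}

\subsection{Order and infinite clusters --- Proof of Lemma~\ref{lem:criterion}}

\begin{proof}[Proof of Lemma~\ref{lem:criterion}]
For the first part, fix a finite set of vertices and colours $a\neq b$. Flipping all $ab$-clusters which meet the set preserves $\nu$, and it exchanges $a$ and $b$ on the set. So $\nu$ is invariant under every transposition of colours.

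For the second part, obtain $\sigma'$ from $\sigma$ by flipping every infinite $12$-cluster of orientation $-1$, and let $\nu'$ be the law of $\sigma'$. It is invariant under parity-preserving translations. A finite cluster has each orientation with equal probability. So $\nu'(\sigma_0=1)-\nu'(\sigma_0=2)$ is the probability that the origin lies in an infinite $12$-cluster, which is positive.

It remains to check that $\nu'$ is an equilibrium measure. The restriction of $(\sigma,\omega)$ to $\Lambda_n$ can be recovered from that of $(\sigma',\omega)$ and the values of $\sigma$ on the boundary of $\Lambda_n$, because clusters which avoid the boundary have not been flipped. So passing to $(\sigma',\omega)$ loses at most $O(n^{d-1})$ entropy in $\Lambda_n$. It does not change the weight~\eqref{eq:joint}. The relative entropy of $(\sigma',\omega)$ with respect to $\Pr_{\Lambda_n}$ is therefore $o(n^d)$, and forgetting $\omega$ cannot increase it.
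\end{proof}

\subsection{Counting vertices and edges --- Proof of Lemma~\ref{lem:identity} and Theorem~\ref{thm:bip}}

\begin{proof}[Proof of Lemma~\ref{lem:identity}]
Write $n_v=\one[\sigma_v=a]$. Counting vertices gives
\begin{equation}\label{eq:vertices}
\sum_{b\neq a}\sum_{K\in\cK_{ab}}o(K)|K|=\sum_v\iota_v\sum_{b\neq a}\big(n_v-\one[\sigma_v=b]\big)=\sum_v\iota_v\,q\,(n_v-1/q).
\end{equation}
Next consider an open edge $uv$ with $u$ even. If neither endpoint has colour $a$, then the edge lies in none of these clusters. Otherwise it lies in exactly one, and the orientation of that cluster is $n_u-n_v$. Hence
\[\sum_{b\neq a}\sum_{K\in\cK_{ab}}o(K)e(K)=\sum_{uv\in\omega,\ u\text{ even}}(n_u-n_v).\]
An edge with $n_u\neq n_v$ is bichromatic, so it is open with probability $t$. The conditional expectation of the last sum is therefore $t\sum_v\iota_v\deg(v)\,n_v$. Since $\sum_v\iota_v\deg v=0$, we may replace $n_v$ by $n_v-1/q$ in this expression. Subtracting it from~\eqref{eq:vertices} proves the lemma, because $|K|-e(K)=1-c(K)$.
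\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
We may assume that $w$ is even. Fix $a\neq b$, condition on $\sigma_w=a$, and let $K_w$ be the $ab$-cluster of $w$. It has orientation $1$, and the orientations of the other $ab$-clusters are still fair signs. By colour symmetry,
\begin{equation}\label{eq:FS}
\rho_G(u,w)=\Pr_G[\sigma_u=a\mid\sigma_w=a]-\Pr_G[\sigma_u=b\mid\sigma_w=a]=\iota_u\Pr_G[u\in K_w\mid\sigma_w=a].
\end{equation}
Thus $\iota_u\rho_G(u,w)=|\rho_G(u,w)|$; this sign rule is due to Ferreira and Sokal~\cite{FS}. We also have $\Pr_G[\sigma_u=a\mid\sigma_w=a]-1/q=\frac{q-1}q\rho_G(u,w)$.

Now average Lemma~\ref{lem:identity} given $\sigma_w=a$. On the left, only the cluster of $w$ contributes, once for each of the $q-1$ choices of $b$. After multiplying by $q/(q-1)$ we obtain
\[\sum_u(q-t\deg u)\,|\rho_G(u,w)|=q\,\big(1-\E[c(K_w)\mid\sigma_w=a]\big).\]
The right-hand side is at most $q$, and it equals $q$ on a tree.
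\end{proof}

By~\eqref{eq:FS}, the susceptibility is the expected size of $K_w$. This gives the first statement of Corollary~\ref{cor:kempe}.

\subsection{Adding a field --- Proof of Lemma~\ref{lem:moment}}

We work on $\Lambda_n$, and implicit constants may depend on $d$, $q$ and $\beta$. Let $M_a=\sum_v\iota_v(\one[\sigma_v=a]-1/q)$. For $\eta\in[0,1]$, let $\E_\eta$ denote expectation when the weight~\eqref{eq:joint} is multiplied by $e^{\eta M_a}$. This does not change the law of $\omega$ given $\sigma$. Changing the orientation of $K\in\cK_{ab}$ from $-1$ to $1$ increases $M_a$ by $|K|$. So, given $\omega$ and the positions of the other colours, $o(K)$ has mean
\[\tau_K=\tanh(\eta|K|/2).\]

When $q=2dt$, the right-hand side of Lemma~\ref{lem:identity} reduces to a boundary term. In this case we use the fact that large clusters contain many cycles.

\begin{lemma}\label{lem:cycles}
If $d\geq2$ and $q=2dt$, then there is an $A_1$ such that, for all $b\neq a$ and $\eta\in[0,1]$,
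\[\E_\eta\sum_{K\in\cK_{ab}}|K|\,\tau_K\leq A_1\,\E_\eta\sum_{K\in\cK_{ab}}c(K)\,\tau_K+O(n^{d-1}).\]
\end{lemma}

\begin{proof}
Let $v$ be at distance more than $6$ from the complement of $\Lambda_n$, and let $Q_v$ be the square $\{v,v+e_1,v+e_2,v+e_1+e_2\}$. Let $\mathcal A_v$ be the event that the four edges of $Q_v$ belong to an $ab$-cluster. Put $\tau(v)=\tau_K$ if $v\in K\in\cK_{ab}$, and $\tau(v)=0$ if $\sigma_v\notin\{a,b\}$.

Take a pair $(\sigma,\omega)$ of positive weight in which $v$ lies in an $ab$-cluster $K$. We claim that it can be changed, within distance $6$ of $v$, into a pair of positive weight in which $\mathcal A_v$ holds and the cluster of $v$ contains $K$. Such a change multiplies the weight by a factor bounded away from zero, and each outcome has boundedly many preimages. So the claim gives $\E_\eta\tau(v)\leq A_1\E_\eta[\tau(v)\one_{\mathcal A_v}]$. The squares $Q_v$ are linearly independent in the cycle space, so a cluster $K$ contains at most $c(K)$ of them. Summing over $v$ then proves the lemma.

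To prove the claim, first colour $Q_v$ with $a$ and $b$ according to the orientation of $K$. This does not alter $K$. On $U=K\cup Q_v$, the colour of a vertex now depends only on its parity. If $\beta>0$, it is enough to close all edges incident to $Q_v\setminus K$ and then to open the four edges of $Q_v$.

If $\beta=0$, then $q=2d$ and all edges are open. Uncolour the neighbours of $Q_v$ outside $U$. What remains is a proper partial colouring. We colour the uncoloured vertices $y$ one at a time, without changing $U$ and without leaving any further vertex uncoloured.

If $y$ has two neighbours in $U$, then these have the same colour, so some colour is free at $y$. Otherwise there are perpendicular unit steps $e$ and $f$ such that $y+e$ and $y\pm f$ lie outside $U$. There are two cases.
\begin{itemize}
\item Both $y+e+f$ and $y+e-f$ lie in $U$. Uncolour $y+e$ and give $y$ a free colour. Then colour $y+e$, which is possible because it has two neighbours in $U$.
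\item One of them lies outside $U$. Then $y$ lies on a unit square disjoint from $U$. Uncolour this square. Each of its vertices has at least two free colours, and a $4$-cycle can be properly coloured from any lists of size two~\cite{ERT}.
\end{itemize}
In the resulting proper colouring, $U$ lies in a single cluster.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
The right-hand side of Lemma~\ref{lem:identity} is $(q-2dt)M_a+O(n^{d-1})$. Taking $\E_\eta$ and using $\tau_K\leq\eta|K|$, we get
\begin{equation}\label{eq:field}
(q-2dt)\,\E_\eta M_a+\sum_{b\neq a}\E_\eta\sum_{K\in\cK_{ab}}c(K)\tau_K\leq q\eta n^d+O(n^{d-1}).
\end{equation}
If $q>2dt$, this gives $\E_\eta M_a\leq O(\eta n^d+n^{d-1})$. If $q=2dt$, the same bound follows from~\eqref{eq:field} and Lemma~\ref{lem:cycles}, since $q\,\E_\eta M_a=\sum_{b\neq a}\E_\eta\sum_K|K|\tau_K$ by~\eqref{eq:vertices}.

Integrating in $\eta$ gives $\log\E_0e^{\eta M_a}\leq O(\eta^2n^d+n^{d-1})$. Exchanging the roles of even and odd vertices gives the same bound for $-M_a$. Finally, $M_a-M_b=\sum_{K\in\cK_{ab}}o(K)|K|$, so
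\[\E_0\prod_{K\in\cK_{ab}}\cosh(\eta|K|)=\E_0e^{\eta(M_a-M_b)}\leq\big(\E_0e^{2\eta M_a}\big)^{1/2}\big(\E_0e^{-2\eta M_b}\big)^{1/2}.\qedhere\]
\end{proof}

\section{Constructing a mirror-positive measure --- Proof of Lemma~\ref{lem:exists}}\label{sec:mirror}

We choose an equilibrium measure which maximises a weighted sum of correlations. If it were not mirror-positive, then gluing together reflected slabs would produce an equilibrium measure with a larger sum.

\subsection{Choosing the measure}

Let $p_j(x)$ be the $j$-step transition probability of simple random walk, and put
\[\cG_r(x)=\sum_{j\geq0}r^jp_j(x),\qquad J(x)=\int_0^{1/2}\cG_r(x)^2\dd r.\]
The function $J$ is non-negative and decays exponentially. Let $\cM$ be the set of equilibrium measures which are invariant under translations and colour permutations. By (F2), the continuous affine functional
\[\ell(\nu)=\sum_xJ(x)\,\nu(\phi_0\phi_x)\]
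has a maximiser on $\cM$. Averaging over the automorphisms which fix the origin, we obtain a symmetric maximiser $\nu$. We will show that it is mirror-positive.

Fix one of the two reflections $\theta$, with normal $\alpha$. Call $\alpha\cdot x$ the \emph{level} of $x$. Adjacent vertices have levels differing by at most one, and reflection in any level is a parity-preserving automorphism of $\Z^d$. Let $L$ be the mirror and let $\HH$ be the set of vertices of positive level.

For $x\in\HH$, let $a_j(x)$ be the probability that a walk from $x$ first hits $L$ at time $j$ and does so at the origin. Put $A_r(x)=\sum_jr^ja_j(x)$. Splitting a walk at its first and last visits to $L$ gives
\[\cG_r(x-\theta y)=\sum_{z,z'\in L}A_r(x-z)\,\cG_r(z-z')\,A_r(y-z')\qquad(x,y\in\HH).\]
The Fourier transform of $\cG_r$ is at least $1/2$. So, in the positive semidefinite order, this kernel dominates $\frac12\sum_zA_r(x-z)A_r(y-z)$. By the Schur product theorem, as kernels on $\HH$,
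\begin{equation}\label{eq:Jpos}
J(x-\theta y)\ \succeq\ \frac14\int_0^{1/2}\Big(\sum_{z\in L}A_r(x-z)A_r(y-z)\Big)^2\dd r\ \succeq\ 0.
\end{equation}

\subsection{Gluing slabs}

Fix $N\geq1$ and $k\geq0$, and let $n$ be large. Let $W$ be the set of vertices with level in $[0,N]$ and at distance at most $n$ from the line $\mathbb R\alpha$. Let $B$ and $B'$ be its faces at levels $0$ and $N$. Sample $\sigma$ from $\nu$ and put $X=\sigma|_W$ and $X^*=(\sigma\circ\theta)|_W$. The pair $(X,X^*)$ is exchangeable, and $X$ and $X^*$ agree on $B$. Hence
\[(\Pi F)(X)=\E[F(X^*)\mid X]\]
defines a self-adjoint contraction on the $L^2$ space of $X$, which fixes every function of $\sigma_B$. Write $\Pi=\Pi_+-\Pi_-$ for its decomposition into positive and negative parts.

Define a Markov step as follows. Given $X$, draw $X^*_1,\dots,X^*_k$ independently from the law of $X^*$ given $X$. Then draw a new copy of $X$ from its conditional law given $Y=(\sigma_B,X_1^*,\dots,X^*_k)$. This step preserves the law of $X$ and the colours on $B$. Its operator $\Pi_k$ is self-adjoint, with $\langle F,\Pi_kF\rangle=\E\big[\E[F(X)\mid Y]^2\big]$.

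For $k\geq1$ and any function $F'$, the average $V=\frac1k\sum_iF'(X_i^*)$ is a function of $Y$. Therefore
\[\langle F,\Pi_kF\rangle\geq2\,\E[F(X)V]-\E[V^2]\geq2\langle F,\Pi F'\rangle-\|\Pi F'\|^2-\|F'\|^2/k.\]
Taking $F'=\Pi(\Pi^2+1/k)^{-1}F$ gives $\Pi_k\succeq\Pi^2(\Pi^2+1/k)^{-1}$. For $\lambda\in[-1,1]$ we have $\lambda^2/(\lambda^2+1/k)\geq\max\{\lambda,0\}-k^{-1/2}$. This is clear if $\lambda\leq k^{-1/2}$, and otherwise the left-hand side is at least $1-k^{-1/2}/\lambda\geq\lambda-k^{-1/2}$. We conclude that
\begin{equation}\label{eq:Pik}
\Pi_k-\Pi\succeq\Pi_--k^{-1/2}.
\end{equation}
There is an analogous step for the face $B'$.

Run a stationary chain $X_0,\dots,X_{n-1}$ which uses the steps for $B'$ and $B$ alternately. Place $X_j$ on the image of $W$ under the successive reflections in levels $N,2N,\dots,jN$. Consecutive slabs agree on their common face, so this defines a random configuration on the union $D_n$ of the slabs. Let $\nu'$ be any subsequential limit as in (F3). It is invariant under colour permutations.

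\begin{lemma}\label{lem:glue}
For all $N$ and $k$, the measure $\nu'$ belongs to $\cM$.
\end{lemma}

\begin{proof}
Every edge of $D_n$ lies inside one slab, so $\nu'$ has the same edge marginals as $\nu$. By (F2), $h(\nu')\leq h(\nu)$, and it suffices to prove equality.

The colours on levels $0,\dots,N$ form a stationary process indexed by $L$. Let $H_N=\lim_nH(X)/|B|$ be its entropy, and define $H_0$ likewise. By strong subadditivity $H_N$ is concave in $N$, and $H_N/N\to h(\nu)$. Hence $H_N-H_0\geq Nh(\nu)$.

The conditional mutual information $I(X;X^*\mid\sigma_B)$, divided by $|B|$, tends to $i_N=2H_N-H_{2N}-H_0$. Since the $X_i^*$ are independent given $X$, a step of the chain contributes entropy at least
\[H(X\mid Y)\geq H(X)-H(\sigma_B)-k\,I(X;X^*\mid\sigma_B),\]
and similarly at $B'$. So (F3) gives
\[h(\nu)\geq h(\nu')\geq(H_N-H_0-k\,i_N)/N.\]
Taking $k=0$ shows that $H_N=H_0+Nh(\nu)$ for every $N$. Thus $i_N=0$, and the same display gives $h(\nu')=h(\nu)$ for every $k$.
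\end{proof}

\subsection{Using maximality}

\begin{proof}[Proof of Lemma~\ref{lem:exists}]
By Lemma~\ref{lem:glue}, $\ell(\nu')\leq\ell(\nu)$. We compare the two sides by sorting the ordered pairs of vertices of $D_n$ according to the number of faces strictly between their levels. A pair with no such face lies in one slab, so it has the same correlation as under $\nu$. The pairs separated only by a given copy of $B$ change the total by $2\mathcal E_B$, where
\[\mathcal E_B=\sum_{x,y\in W\setminus B}J(x-\theta y)\,\langle\phi_x,(\Pi_k-\Pi)\phi_y\rangle.\]
Copies of $B'$ contribute $2\mathcal E_{B'}$ in the same way. The remaining pairs are more than $N$ apart, and all correlations lie in $[-1,1]$. There are about $n/2$ faces of each type, and $|D_n|\sim nN|B|$. Hence
\[\limsup_{n\to\infty}\frac{\mathcal E_B+\mathcal E_{B'}}{|B|}\leq\delta_N:=2N\sum_{\|x\|_1>N}J(x).\]
Apply~\eqref{eq:Jpos} and~\eqref{eq:Pik} at both faces, discard the non-negative main term at $B'$, and let $k\to\infty$. This gives
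\begin{equation}\label{eq:negsmall}
\limsup_{n\to\infty}\frac1{|B|}\sum_{x,y\in W\setminus B}J(x-\theta y)\,\langle\phi_x,\Pi_-\phi_y\rangle\leq\delta_N,
\end{equation}
and $\delta_N\to0$ as $N\to\infty$.

For $x,y\in\HH$, define along suitable subsequences
\[\Gamma(x,y)=\lim_{N\to\infty}\lim_{n\to\infty}\frac1{|B|}\sum_{z\in B}\langle\phi_{x+z},\Pi_-\phi_{y+z}\rangle,\]
where $\phi$ is read as $0$ outside $W$. This kernel is positive semidefinite, bounded by $1$, and invariant under translations by $L$. Write $\Gamma(x,y)=\langle v_x,v_y\rangle$ for vectors $v_x$ in a Hilbert space. We claim that they all vanish.

For an $L$-invariant kernel $Q$ with $|Q(x,y)|\leq J(x-\theta y)$, put
\[[Q]=\sum_{j\geq1}\sum_{y\in\HH}Q(je_1,y)\,\Gamma(je_1,y).\]
If $Q\succeq0$ then $[Q]\geq0$, since $[Q]$ is a limit of the non-negative sums $|B|^{-1}\sum_{x,y\in W\setminus B}Q(x,y)\Gamma(x,y)$. By~\eqref{eq:negsmall} and dominated convergence, $[J(x-\theta y)]\leq0$. So~\eqref{eq:Jpos} yields
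\[\int_0^{1/2}\sum_{z\in L}\Big\|\sum_{x\in\HH}A_r(x)A_r(x-z)\,v_x\Big\|^2\dd r=0.\]
For each $z$ the vector inside the norm is a power series in $r$, and all its coefficients must vanish.

Suppose that $v_x=0$ on all levels below $j$. A walk from level $i$ needs at least $i$ steps to reach $L$, so the coefficient of $r^{2j}$ is $\sum_{\alpha\cdot x=j}a_j(x)a_j(x-z)v_x$. Take $z=0$ for the axis reflection and $z=j(e_1+e_2)$ for the diagonal one. In both cases the only non-zero coefficient in this sum is at $x=je_1$. Thus $v_{je_1}=0$, and by $L$-invariance $v_x=0$ on level $j$. The claim follows by induction.

Finally, let $F=\sum_{x\in\HH}f(x)\phi_x$ be a finite sum and let $g$ depend on finitely many sites of $L$. If both are supported in $W$, then $\Pi_-g=0$, and so
\[\nu\big((F+g)\,\theta(F+g)\big)=\langle F+g,\Pi(F+g)\rangle\geq-\langle F,\Pi_-F\rangle.\]
The left-hand side is unchanged by translations in $L$. Averaging over them and taking limits, it is at least $-\sum_{x,y}f(x)f(y)\Gamma(x,y)=0$. Terms $\phi_x$ with $x\in L$ can be absorbed in $g$, and the general case of Definition~\ref{def:mirror} follows by approximation in $L^2(\nu)$.
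\end{proof}

\section{Analysing the two-point function}\label{sec:twopoint}

We first prove~\eqref{eq:G}. Let $\xi=\frac1d\sum_i\cos k_i$, where $k$ is uniform on the torus. Since $\xi$ and $-\xi$ have the same law,
\[G_d=\E\frac1{1-\xi}=\E\frac1{1-\xi^2}=1+\frac1{2d}+\Big(\frac3{4d^2}-\frac3{8d^3}\Big)+\E\frac{\xi^6}{1-\xi^2}.\]
We have $\E\xi^{12}=O(d^{-6})$. Also $\E(1-\xi^2)^{-2}$ is finite for $d=5$, and by Jensen's inequality it is non-increasing in $d$. So the last term is $O(d^{-3})$ by the Cauchy--Schwarz inequality.

\subsection{Convexity --- Proof of Proposition~\ref{prop:convex}}

Let
\[w(k)=\frac{e^{s\cos k}}{I_0(s)}=1+2\sum_{a\geq1}\gamma_a\cos(ak),\]
so that $\gamma_1=m$. Dots denote derivatives with respect to $m$.

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
For $3\leq j\leq d$, define $\varepsilon_j$, $u_j$, $P_j$ and $\Phi_j$ as in Section~\ref{sec:convex}, using only the first $j$ coordinates. Then $\Phi_j=\int\varepsilon_j^2\prod_{i\leq j}w(k_i)\dd S$. By the symmetry of $S$,
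\begin{equation}\label{eq:second}
\Phi_j''=j\int\varepsilon_j^2\,\ddot w(k_1)\prod_{i=2}^jw(k_i)\dd S+j(j-1)\int\varepsilon_j^2\,\dot w(k_1)\dot w(k_2)\prod_{i=3}^jw(k_i)\dd S.
\end{equation}
Multiplication by $\varepsilon_j$ corresponds to replacing $\phi_x$ by
\[\chi_x=j\phi_x-\frac12\sum_{i=1}^j(\phi_{x+e_i}+\phi_{x-e_i}).\]

\noindent{\bf Step 1: the second term of~\eqref{eq:second}.}
Let $r(y)$, for $y\in\Z e_3+\dots+\Z e_j$, be the Fourier coefficients of $\prod_{i=3}^jw(k_i)^{1/2}$. They are real, even and absolutely summable. Put
\begin{equation}\label{eq:F}
F=\sum_{a\geq1}\sum_y\dot\gamma_a\,r(y)\,\chi_{ae_1+y}.
\end{equation}
Since $a\geq1$, only sites with $x_1\geq x_2$ occur in $F$. For the diagonal reflection, $\theta F$ is the same sum with $e_2$ in place of $e_1$. As $S$ is invariant under changing the sign of any coordinate, the second integral in~\eqref{eq:second} equals $4\nu(F\,\theta F)\geq0$.
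\vskip0.2cm

\noindent{\bf Step 2: the first term of~\eqref{eq:second}.}
Let $V(a)=\int\varepsilon_j^2\cos(ak_1)\prod_{i=2}^jw(k_i)\dd S$. Put $F_a=\sum_y\tilde r(y)\chi_{ae_1+y}$, where $\tilde r$ lists the Fourier coefficients of $\prod_{i=2}^jw(k_i)^{1/2}$. For the axis reflection, $V(a+a')=\nu(F_a\,\theta F_{a'})$. So the matrix $(V(a+a'))_{a,a'\geq1}$ is positive semidefinite. Since $V$ is bounded, Hamburger's theorem gives a positive measure $\zeta$ on $[-1,1]$ with $V(a)=\int\lambda^{a-2}\dd\zeta(\lambda)$ for $a\geq2$.

As $\ddot\gamma_1=0$, the first integral in~\eqref{eq:second} is $2\int\sum_{a\geq2}\ddot\gamma_a\lambda^{a-2}\dd\zeta$. By continuity, it suffices to show for $0<|\lambda|<1$ that
\[2\sum_{a\geq2}\ddot\gamma_a\lambda^a=\frac1{2\pi}\int_{-\pi}^{\pi}\ddot w(k)\,\frac{1-\lambda^2}{1-2\lambda\cos k+\lambda^2}\dd k\geq0.\]
Now $\ddot w/w$ is a quadratic polynomial in $\cos k$ with positive leading coefficient, and $\ddot w$ is orthogonal to $1$ and $\cos k$. So the polynomial has two distinct roots in $(-1,1)$. The fraction in the integral is a convex function of $\cos k$. Subtract from it the affine function of $\cos k$ which agrees with it at the two roots. This leaves the integral unchanged and makes the integrand non-negative.

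Steps 1 and 2 together show that
\begin{equation}\label{eq:lower}
\Phi_j''\geq4j(j-1)\,\nu(F\,\theta F)\geq0.
\end{equation}

\noindent{\bf Step 3: $\Phi_j(m)\to0$ as $m\to1$.}
As $s\to\infty$, $P_j(s)$ has order $s^{-j/2}$. Also $u_j(s)\to0$, because $C(x)\to0$. The inequality $y^2e^{-y/2}\leq4$ for $y\geq0$ gives $u_j''(s)\leq4s^{-2}u_j(s/2)$. This proves the assertion for $j=3$.

Suppose that it holds for some $j<d$. By convexity $\Phi_j(m)\leq(1-m)\Phi_j(0)$, which says that $u_j''=O(-P_j')$. Integrating twice from infinity gives $u_j(s)=O(s^{1-j/2})$. Since $u_{j+1}\leq u_j$, we get $u_{j+1}''(s)=O(s^{-1-j/2})=o(P_{j+1}(s))$. This completes the induction.
\vskip0.2cm

\noindent{\bf Step 4.}
Take $j=d$. The function $\Phi$ is non-negative and convex, and it tends to $0$. So $\Phi'$ is bounded, and $-(1-m)\Phi'-\Phi$ tends to $0$ as $m\to1$. The derivative of this last expression is $-(1-m)\Phi''$, which gives~\eqref{eq:Rprime}.

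Finally, $S(\{0\})=\lim_{s\to\infty}u(s)=0$ and $R\dd\mu=u''\dd s$. By Fubini's theorem, $\int R\dd\mu=\int\varepsilon\dd S=d(1-C(e_1))$ and $\int sR\dd\mu=S(\{\varepsilon>0\})=1$.
\end{proof}

\subsection{The case $q=2d-1$ --- Proof of Lemma~\ref{lem:strict}}

Let $\nu$ be as in Lemma~\ref{lem:strict}, let $\theta$ be the diagonal reflection, and put $z=e_1+e_2$. The vertex $e_1$ has two neighbours on the mirror, namely $0$ and $z$. When they have the same colour, together they exclude only one colour at $e_1$, whereas the linear expression $\chi_{e_1}$ counts both of them. We will use~\eqref{eq:CS} to turn this discrepancy into a lower bound. We first bound some correlations.

\begin{lemma}\label{lem:small}
We have $C(z)=O(d^{-2})$ and $C(2e_1)\leq C(z)$. Also $C(z+y)\leq C(z)$ for all $y\in\Z e_3+\dots+\Z e_d$.
\end{lemma}

\begin{proof}
Mirror positivity for $\phi_{e_1}-\phi_{-e_2}$ gives $2C(z)-2C(2e_1)\geq0$. For $\phi_{e_1}-\phi_{e_1+y}$ it gives $2C(z)-2C(z+y)\geq0$.

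For the first assertion we estimate $u(1/d)$ in two ways. Recall that $C(e_1)=\frac1{2d-2}=\frac1{2d}+O(d^{-2})$. Since $R$ is non-increasing,
\[-u'(s)=\int_s^\infty R\dd\mu\leq d\,(1-C(e_1))\,P(s).\]
For $0\leq\tau\leq1$ we have $P(\tau/d)=e^{-\tau}\big(1+\frac{\tau^2}{4d}\big)+O(d^{-2})$. Using~\eqref{eq:G}, we get
\[e\,u(1/d)\leq e\,(1-C(e_1))\Big(G_d-\int_0^1P(\tau/d)\dd\tau\Big)=\Big(1-\frac1{2d}\Big)\Big(1+\frac5{4d}\Big)+O(d^{-2}).\]
The right-hand side is $1+\frac3{4d}+O(d^{-2})$. On the other hand, $C\geq0$, so
\[e\,u(1/d)=\sum_{j\geq0}\frac1{j!}\sum_xp_j(x)C(x)\geq1+\frac1{2d}+\frac12\Big(\frac1{2d}+\frac{d-1}d\,C(z)\Big).\]
Comparing the two estimates gives $C(z)=O(d^{-2})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:strict}]
Let $s\leq T/d$. Implicit constants may now depend on $T$. Let $F$ be given by~\eqref{eq:F} with $j=d$. For $y\in\Z e_3+\dots+\Z e_d$ put
\[\psi_y=\phi_y\,\one[\sigma_y=\sigma_{y+z}]=\tfrac12(\phi_y+\phi_{y+z})\,\one\big[\sigma_y,\sigma_{y+z}\in\{1,2\}\big].\]
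This is a function of the colours on the mirror. Let $r^*$ list the Fourier coefficients of $\prod_{i=3}^dw(k_i)^{-1/2}$, and take $g=\sum_yr^*(y)\psi_y$. Write
\[p=\nu(\psi_0^2)=\nu(\sigma_0=\sigma_z)=\frac{1+(q-1)C(z)}q\geq\frac1{2d}.\]

\noindent{\bf Step 1: $\nu(Fg)\leq-p/5$.}
The functions $r$ and $r^*$ are even and are inverse to each other under convolution. By translation invariance,
\[\nu(Fg)=\sum_{a\geq1}\dot\gamma_a\,\nu(\chi_{ae_1}\psi_0).\]
By~\eqref{eq:connect} and colour symmetry, for every $x$,
\[0\leq\nu(\phi_x\psi_0)\leq\min\big\{p,\ \tfrac12\big(C(x)+C(x-z)\big)\big\}.\]
We have $\nu(\phi_0\psi_0)=\nu(\phi_z\psi_0)=p$. Given $\sigma_0=\sigma_z=1$, the colour of $e_1$ is uniform on the other $q-1$ colours, so $\nu(\phi_{e_1}\psi_0)=p/(q-1)$. Discarding the other neighbours of $e_1$, we obtain for $d\geq3$
\[\nu(\chi_{e_1}\psi_0)\leq\frac{dp}{2d-2}-p\leq-\frac p4.\]
Similarly, Lemma~\ref{lem:small} gives $\nu(\chi_{2e_1}\psi_0)\leq d\,C(z)=O(1/d)$. For $a\geq3$ we use $|\nu(\chi_{ae_1}\psi_0)|\leq2dp$.

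We have $\dot\gamma_1=1$ and $\dot w=(\cos k-m)e^{s\cos k}/(m'(s)I_0(s))$. Expanding the exponential shows that, for small $s$, $0\leq\dot\gamma_2=O(s)$ and $\sum_{a\geq3}|\dot\gamma_a|=O(s^2)$. Therefore
\[\nu(Fg)\leq-p/4+O(d^{-2})+O(p/d)\leq-p/5\]
for large $d$.
\vskip0.2cm

\noindent{\bf Step 2: $\nu(g^2)\leq(1+o(1))p$.}
Let $S_\psi$ be the spectral measure of the field $(\psi_y)$. It has total mass $p$. Put $\xi=\frac1{d-2}\sum_{i=3}^d\cos k_i$. Then $\int\xi^2\dd S_\psi$ is the mean of $\nu(\psi_0\psi_y)$, where $y$ is the endpoint of a two-step walk in the last $d-2$ coordinates. For such a $y\neq0$, \eqref{eq:connect} and Lemma~\ref{lem:small} give
\[\nu(\psi_0\psi_y)\leq\tfrac14\big(2C(y)+C(y+z)+C(y-z)\big)\leq C(z).\]
Hence $\int\xi^2\dd S_\psi\leq p/(2d-4)+C(z)=O(p/d)$, and so $\int|\xi|\dd S_\psi=O(p/\sqrt d)$. Since $I_0(s)^d=1+O(1/d)$,
\[\nu(g^2)=I_0(s)^{d-2}\int e^{-s(d-2)\xi}\dd S_\psi\leq I_0(s)^d\int\big(1+Te^T|\xi|\big)\dd S_\psi=(1+o(1))\,p.\]

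By~\eqref{eq:CS}, the two steps give $\nu(F\,\theta F)\geq p/30\geq1/(60d)$ for large $d$. Then~\eqref{eq:lower} gives $\Phi''\geq(d-1)/15\geq d/16$.
\end{proof}

\end{document}
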